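# Sorting entropy: a deterministic sparse Walsh–Hadamard transform in time k·polylog N, and extractors with constant entropy loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic, non-adaptive sparse Walsh–Hadamard transform that runs in time $k\,(\log N)^{O(1)}$, as asked for by Cheraghchi and Indyk. The main ingredient is a new construction of linear condensers, modelled on the AKS sorting network. For constant error it also gives explicit linear extractors and lossless condensers with seed length $O(\log n\log\log n)$ and output length optimal up to an additive constant. The best previous seed length was $O(\log^2 n)$, even for nonlinear maps. We also obtain explicit subspaces of $\ell_1^N$ of dimension $(1-o(1))N$ with polylogarithmic distortion, and a deterministic robust sparse Fourier transform over every cyclic group in time $kN^{o(1)}$.

## 1. Results and previous work

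Logarithms are base 2. We write $\sigma_k(x)_p$ for the $\ell_p$ distance from $x$ to the set of $k$-sparse vectors. For $x\in\mathbb R^{\mathbb F_2^n}$, put $N=2^n$ and $\hat x(t)=\sum_i(-1)^{\langle t,i\rangle}x_i$.

**Theorem 1.** Let $1\le k\le N$, $0<\varepsilon\le1$ and $p\in\{1,2\}$. Suppose the entries of $\hat x$ are $b$-bit integers. A deterministic algorithm reads $\hat x$ at $k\cdot\mathrm{poly}(n/\varepsilon)$ positions that do not depend on $x$, and outputs a $k$-sparse $y$ with
$$\|x-y\|_p\le\sigma_k(x)_p+\varepsilon k^{1/p-1}\sigma_k(x)_1.\tag{1}$$
Its running time, including the construction of the positions, is $k^{2-1/p}\,\mathrm{poly}(n,b,1/\varepsilon)$.

For $p=1$ this is $(1+\varepsilon)$-approximate $\ell_1/\ell_1$ recovery in time linear in $k$. Cheraghchi and Indyk [CI] obtained a constant approximation factor in time $k^{1+\alpha}n^{2/\alpha+O(1)}$ and named $k\,n^{O(1)}$ as the goal. See [CL] for a recent comparison of algorithms. Even with arbitrary linear measurements, the best explicit schemes I know of use $k^{1+\alpha}n^{O(1/\alpha)}$ or $k\,2^{(\log\log N)^{O(1)}}$ measurements [Ind, BGIKS].

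Theorem 1 rests on the next result. A random linear map is *explicit with seed length $d$* if its matrix is computed in polynomial time from $d$ uniform bits.

**Theorem 2.** Fix $\varepsilon>0$. For all integers $1\le\kappa\le n$ there are explicit random linear maps $h$ on $\mathbb F_2^n$ of the following three kinds. In (a) and (b) the seed length is $O(\log n+\log\kappa\log\log\kappa)$. Constants may depend on $\varepsilon$.

* **(a) Lossless condenser.** The output has $\kappa+O(1)$ bits, and $\mathbb E|h(S)|\ge(1-\varepsilon)|S|$ whenever $|S|\le2^\kappa$.
* **(b) Strong extractor.** The output has $\kappa-O(1)$ bits. For every $X$ of min-entropy at least $\kappa$, the statistical distance of $h(X)$ from uniform is at most $\varepsilon$ on average over $h$.
* **(c) Logarithmic seed.** The seed length is $O(\log n)$, the output has $\kappa+O(1)$ bits, and $\mathbb E|h(S)|=\Omega(|S|/\kappa^{1/5})$ whenever $|S|\le2^\kappa$.

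Previously, constant entropy loss required seed length $O(\log n+\log^2\kappa)$ [GUV], improving on [RRV]. With seed length $O(\log n)$, the best loss for general $\kappa$ was $\kappa/\mathrm{polylog}\,n$ [DKSS, TU].

Part (a) gives lossless expanders for sets of size $K$, with left degree $D=(\log N)^{O(\log\log\log N)}$ and $O(KD)$ right vertices. Earlier constructions with that right side derive from such extractors [CRVW], and their degree bounds are no better than $(\log N)^{O(\log\log N)}$. Part (c) is a linear counterpart of the nonlinear dispersers of [TUZ].

**Corollary 3.** For every $m\le N$ there is an explicit $\Omega\subseteq\mathbb F_2^n$ with $|\Omega|\le m$ such that $\hat z|_\Omega=0$ implies $\|z\|_2\le n^{O(1)}\|z\|_1/\sqrt m$.

Taking $m=\lfloor N/n\rfloor$ gives a subspace of $\ell_1^N$ of dimension $(1-o(1))N$ and distortion $(\log N)^{O(1)}$. The previous explicit bound was $(\log N)^{O(\log\log\log N)}$ [GLR].

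**Theorem 4.** Fix $\varepsilon,C>0$ and $p\in\{1,2\}$. For all integers $1\le k\le N$ there is a deterministic algorithm that reads $k\Lambda$ fixed entries of the discrete Fourier transform of $x\in\mathbb C^{\mathbb Z_N}$, where $\Lambda=(\log N)^{O((\log 2k)^{2/3})}$. It uses $k^{2-1/p}\Lambda$ arithmetic operations. Its $k$-sparse output satisfies (1) up to an additive $N^{-C}\|x\|_1$.

Here $\Lambda=N^{o(1)}$ always, and $\Lambda=k^{o(1)}$ when $\log k\ge(\log\log N)^4$. For general signals the previous deterministic bound was $k^2\,\mathrm{polylog}\,N$ [Iw, LN]. Breaking that quadratic barrier is the open problem that motivated [CI].

**What is not proved.** We do not reach seed length $O(\log n)$ in Theorem 2(a,b), or time $k\,\mathrm{polylog}\,N$ for cyclic groups. We prove no restricted isometry property; see [KM] for that problem. Our constants are very large.

**Method.** Fix $x\in S$. Along a flag of subspaces $K$, think of the increments of $\log|S\cap(x+K)|$ as a string of zeros and ones. If the string is sorted, the quotients near the transition are an optimal condenser and an optimal extractor.

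Section 3 builds a weak comparator that uses a constant number of random bits. Section 4 amplifies it. Section 5 repeatedly halves the unsorted region while correcting earlier mistakes, following the strategy of [AKS]. Parallel operations share their random bits, so the seed length is proportional to the depth. Section 6 removes the remaining error. Section 7 gives a decoder that needs only the weak guarantee (c), and Section 8 applies it to cyclic groups.

## 2. Cited tools

**(T1) Dimension expanders** ([BY], via [DS]). There are constants $d,\alpha>0$ with the following property. For every large $\ell$ one can compute $T_1,\dots,T_d\in\mathbb F_2^{\ell\times\ell}$ in polynomial time such that $\dim\sum_iT_iW\ge(1+\alpha)\dim W$ for every subspace $W$ of dimension at most $\ell/2$.

**(T2) Balog–Szemerédi–Gowers** [TV, Theorem 2.29]. Let $P\ge2$ and $Y\subseteq A\times B$, with $|Y|\ge|A||B|/P$ and $|\{a+b:(a,b)\in Y\}|\le P\sqrt{|A||B|}$. Then there are $A'\subseteq A$ and $B'\subseteq B$, of relative densities at least $P^{-O(1)}$, with $|A'+B'|\le P^{O(1)}\sqrt{|A||B|}$.

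**(T3) Polynomial Freiman–Ruzsa** [GGMT]. A nonempty $A\subseteq\mathbb F_2^\ell$ with $|A+A|\le P|A|$ is covered by $2P^{12}$ cosets of a subspace of size at most $|A|$.

**(T4) The linear GUV condenser** ([GUV]; [CI, Appendix A]). There is an explicit random linear map $h$ on $\mathbb F_2^n$ with seed length $O(\log(n/\delta))$ and output length at most $\frac32\kappa+O(\log(n/\delta))$ such that $\mathbb E|h(S)|\ge(1-\delta)|S|$ whenever $|S|\le2^\kappa$.

**(T5) Small-bias sets** [NN]. There is an explicit list $(v_u)_{u\in\{0,1\}^a}$ in $\mathbb F_2^n$, with $a=O(\log n)$, such that every nonzero linear functional equals 1 on at least a quarter of the list.

**(T6) Designs.** One can construct $a$-element sets $I_1,\dots,I_m\subseteq[d]$ in either of two ways.

1. If $a=O(\log w)$ and $m\le w$, one can have $d=O(\log w)$ and $|I_i\cap I_j|\le0.05\log w$ for $i\ne j$, in time $\mathrm{poly}(w)$ [NW, Tre].
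2. One can have $d=O(a^2\log 2m)$ and $\sum_{i<j}2^{|I_i\cap I_j|}\le m$ for all $j$, in time $\mathrm{poly}(a,m)$ [RRV].

Whenever we choose a basis or an intermediate subspace arbitrarily, we use a fixed polynomial-time rule.

## 3. A comparator with constant seed

Li and Zhong [LZ] used (T1)–(T3) to build linear somewhere condensers. The next lemma is an averaged, two-sided version of their idea.

**Lemma 5.** There are constants $c\in(0,\frac14]$, $C_0$ and $D$, with $D$ a power of two, such that the following holds. For every $\ell$ there are explicit linear surjections $\pi_1,\dots,\pi_D:\mathbb F_2^{2\ell}\to\mathbb F_2^\ell$ such that every nonempty $Y$ satisfies
$$\mathbb E_t\log|\pi_tY|\ge\Gamma(\log|Y|)-C_0,\qquad\text{where }\ \Gamma(j)=\tfrac j2+c\min(j,2\ell-j).$$

*Proof.* Bounded $\ell$ is absorbed by $C_0$. Add to the maps in (T1) their transposes and $T_0=I$. For every subspace $W$, the space $W'=\sum_iT_iW$ then satisfies
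$$\dim W'-\dim W\ge\tfrac{\alpha}{1+\alpha}\min(\dim W,\ell-\dim W).\tag{2}$$
For $\dim W\le\ell/2$ this is (T1). Otherwise apply (T1) to $W'^\perp$, which every $T_i$ maps into $W^\perp$.

Write points as $(a,b)$, and consider the maps $a$, $b$ and $a+T_ib$. Let $j=\log|Y|$ and $J=2^{j/2}$. Let $P\ge2$ be minimal such that each of these maps takes at most $PJ$ values on $Y$. Write $\approx$ for equality up to a factor $P^{O(1)}$.

Take any $Y'\subseteq Y$ with $|Y'|\approx J^2$. Discard the pairs whose first coordinate occurs fewer than $|Y'|/(2PJ)$ times in $Y'$. At least half remain, and their coordinate projections $A,B$ have size $\approx J$. By (T2) there are $A'\subseteq A$ and $B'\subseteq B$ with $|A'|\approx|B'|\approx|A'+B'|\approx J$. Ruzsa's triangle inequality gives $|A'+A'|\le|A'+B'|^2/|B'|\approx J$. By (T3), some coset of a subspace of size $\approx J$ contains $\approx J$ points of $A'$. Thus $\approx J^2$ pairs of $Y'$ have their first coordinate in this coset.

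Apply this argument to $Y$, and then to the resulting subset with the coordinates exchanged. We get subspaces $V,W$ of size $\approx J$ such that $Y$ has density $\approx1$ in a coset of $V\times W$. Passing to a linear image cannot decrease relative density, so $|V+T_iW|\approx J$ for all $i$. Hence
$$\dim W'\le\dim V+\sum_i\big(\dim(V+T_iW)-\dim V\big)\le\dim W+O(\log P).$$
Since $\dim W=j/2+O(\log P)$, inequality (2) gives $\min(j,2\ell-j)=O(\log P)$.

Call $\log|\pi Y|-j/2$ the *gain* of $\pi$. We have shown that some map has gain at least $\Omega(\min(j,2\ell-j))-1$. Let $\pi_1,\dots,\pi_D$ list both members of each of the pairs $(a,b)$, $(a,a+b)$ and $(b,a+T_ib)$, repeating pairs to make $D$ a power of two.

Each pair is jointly injective, so its two gains have nonnegative sum. If $\Sigma$ is the total gain of the list, every pair sum therefore lies in $[0,\Sigma]$. All three pairs among $a,b,a+b$ are present, so these three gains have absolute value at most $\Sigma$. Every gain is then at most $2\Sigma$. So the average gain is at least $1/(2D)$ times the maximum gain. ∎

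For subspaces $A\subseteq B$ with $\dim B/A=2\ell$, identify $B/A$ with $\mathbb F_2^{2\ell}$. Let $M_t(A,B)$ be the preimage of $\ker\pi_t$ in $B$. It lies halfway between $A$ and $B$.

**Definition.** Let $\mathcal K$ be a family of subspaces. A function $g:\mathcal K\to\mathbb R$ is a *$\tau$-profile* if the following hold for all $A\subseteq B$ in $\mathcal K$, with $j=g(B)-g(A)$.

* **(P1)** $0\le j\le\dim B/A$.
* **(P2)** If $\dim B/A=2\ell$ and every $M_t(A,B)$ is in $\mathcal K$, then
$$\mathbb E_t\,g(M_t(A,B))\le\tfrac12\big(g(A)+g(B)\big)-c\min(j,2\ell-j)+\tau .$$

**Lemma 6.** Let $S\subseteq E=\mathbb F_2^{2w}$ with $|S|\le2^w$, and let $\mathcal K$ contain $0$ and $E$. There is $\tau=O(\log(w|\mathcal K|))$ such that, for all but a $2/w$ fraction of $x\in S$, some $\tau$-profile $g$ with $g(0)=0$ is everywhere within $\tau$ of
$$f(K)=\log|S\cap(x+K)|.$$

*Proof.* Put $\delta=1/(w|\mathcal K|^2)$. Fix $A,B$ as in (P2), and write $M_t=M_t(A,B)$. In each coset of $B$, classify the points of $S$ by the integer parts of their values $f(A),f(M_1),\dots,f(M_D)$. There are at most $Q=(w+1)^{D+1}$ classes per coset. Discard the classes that hold less than a $\delta/Q$ fraction of the points of $S$ in their coset. This removes at most $\delta|S|$ points.

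For a remaining $x$, let $Y$ be the image of its class in $(x+B)/A$. Each coset of $A$ meeting the class holds at most $2^{f(A)+1}$ points of $S$. Each coset of $M_t$ meeting it holds at least $2^{f(M_t)-1}$. Therefore
$$\log|Y|\ge f(B)-f(A)-\log(2Q/\delta),\qquad\log|\pi_tY|\le f(B)-f(M_t)+1.$$
The function $\Gamma$ is increasing and 1-Lipschitz on $\mathbb R$. So Lemma 5 gives (P2) for $f$, with error $O(\log(w/\delta))$.

Next fix $K,K'\in\mathcal K$, and put $r=\dim(K+K')/K'$. In each coset of $K+K'$, discard the cosets of $K'$ that hold less than a $\delta2^{-r}$ fraction of its points of $S$. This removes at most $\delta|S|$ points. The remaining points satisfy $f(K)\le f(K+K')\le f(K')+r+\log(1/\delta)$.

Over all pairs of subspaces we have discarded at most $2|S|/w$ points. For any other $x$, define
$$g(K)=\min_{K'\in\mathcal K}\big[f(K')+\dim(K+K')/K'\big].$$
Each function in the minimum satisfies (P1), so $g$ does too. Also $g(0)=0$ and $f-\log(1/\delta)\le g\le f$. Thus (P2) passes from $f$ to $g$ after enlarging $\tau$. ∎

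## 4. Amplifying the comparator

A *complete flag* from $A$ to $B$ is a chain with one subspace of each intermediate dimension. In the next lemma it is essential that the errors are proportional to $j$ and to $s-j$, which may be much smaller than $s$.

**Lemma 7.** Let $0<\eta<\frac12$. There are $m=O(\log(1/\eta))$ and a polynomial-time procedure SPLIT that uses $O(m)$ random bits. Given $A\subseteq B$ with $s=\dim B/A\ge40m$, it outputs a complete flag from $A$ to $B$ with the following property.

Let $g$ be a $\tau$-profile, $\tau\ge1$, on a family containing every subspace the procedure can produce. Put $j=g(B)-g(A)$, and let $F$ be the member of the flag of codimension $r$ in $B$.

1. If $j\le r-s/10$, then $\mathbb E[g(F)-g(A)]\le\eta j+O(m\tau)$.
2. If $j\ge r+s/10$, then $\mathbb E[g(F)+r-g(B)]\le\eta(s-j)+O(m\tau)$.

*Proof.* Choose $m\ge40$ with $2e^{-cm/20}\le\eta$, and put $\ell=\lfloor s/m\rfloor$. Start with any chain $A=F_0\subset\dots\subset F_m\subseteq B$ with $\dim F_i/A=i\ell$.

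Perform $T=O(m)$ steps, alternating between the odd and the even indices $0<i<m$. In each step draw one $t\in[D]$, and replace $F_i$ by $M_t(F_{i-1},F_{i+1})$ for all $i$ of that parity. Finally, refine the chain arbitrarily to a complete flag.

We use an exponential potential, familiar from the asymmetric exclusion process. Let $y_i=c\,(g(F_i)-g(A))/\ell$. By (P1), its increments lie in $[0,c]$. When index $i$ is updated, put
$$\bar y=\tfrac12(y_{i-1}+y_{i+1}),\qquad\Delta=y_{i+1}-y_{i-1},\qquad\mu=\min(\Delta,2c-\Delta)\le c.$$
By (P1), the new $y_i$ lies in an interval of length $\mu$. By (P2), its conditional mean is at most $\bar y-c\mu+c\tau/\ell$. Hoeffding's lemma gives
$$\mathbb E_te^{y_i}\le\exp\big(\bar y-c\mu+\mu^2/8+c\tau/\ell\big)\le\exp\big(\bar y-c\mu/2+c\tau/\ell\big).$$
Let $\beta=1/(1+e^c)$. Since $\ln\cosh$ has slope at most $c/2$ on $[0,c/2]$,
$$\beta e^{y_{i+1}}+(1-\beta)e^{y_{i-1}}=e^{\bar y}\,\frac{\cosh((c-\mu)/2)}{\cosh(c/2)}\ge e^{\bar y-c\mu/4}.$$
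Combining the last two displays gives a linear recursion:
$$\mathbb E_te^{y_i}\le e^{c\tau/\ell}\big(\beta e^{y_{i+1}}+(1-\beta)e^{y_{i-1}}\big).$$

The averaging operator $u_i\mapsto\beta u_{i+1}+(1-\beta)u_{i-1}$ fixes the sequences $1$ and $e^{ci}$. It multiplies $e^{ci/2}$ by $\theta=1/\cosh(c/2)<1$. Let $Z=e^{cj/\ell}-1$. By induction, every index updated in step $T'$ satisfies, after that step,
$$\mathbb Ee^{y_i}\le e^{T'c\tau/\ell}\big(1+Ze^{-c(m-i)}+Z\theta^{T'}e^{ci/2}\big).$$
Indeed, the bound holds for all indices when $T'=0$, and it always holds at $i=0$ and $i=m$. Every other neighbour of an updated index was updated in the previous step.

Choose $T=O(m)$ with $\theta^{T-1}\le e^{-3cm/2}$. At the end, the bracket is at most $1+2Ze^{-c(m-i)}$ for every $i$. Jensen's inequality and the bound $Z\le(cj/\ell)e^{cj/\ell}$ give
$$\mathbb E[g(F_i)-g(A)]\le T\tau+2j\exp\!\Big(-\frac c\ell\big((m-i)\ell-j\big)\Big).\tag{3}$$

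For part 1, take the smallest $F_i$ containing $F$. It exists because $r\ge s/10>m$. Then $g(F)\le g(F_i)$, and
$$(m-i)\ell-j\ge r-m-\ell-j\ge s/20\ge m\ell/20.$$
So (3) proves part 1.

For part 2, put $g^*(K)=g(K)+\dim B/K$ and read the chain downwards. Along an interval of length $2\ell$, an increment $u$ of $g$ becomes an increment $2\ell-u$ of $g^*$. So (P1) and (P2) keep their form, and the total increase of $g^*$ is at most $s-j$. The proof of (3) now gives
$$\mathbb E[g^*(F_i)-g^*(F_m)]\le T\tau+2(s-j)\exp\!\Big(-\frac c\ell\big(i\ell-(s-j)\big)\Big).$$
Take the largest $F_i\subseteq F$. Then $i\ell-(s-j)\ge j-r-\ell-m\ge m\ell/20$. Finally, $g^*(F)\le g^*(F_i)$ and $g^*(F_m)\le g(B)+m$. ∎

## 5. Sorting with error correction

In Lemmas 8–10, $w$ exceeds a large absolute constant, and
$$(\log w)^{-2}\le\eta\le10^{-7},\qquad\rho=(1-6000\eta)^{2\log w},\qquad E=\mathbb F_2^{2w}.$$

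**Lemma 8.** There are $d=\Theta(w^{3/4})$ and an explicit random subspace $L\subseteq E$ of dimension $w-d$, with seed length $O(\log w\log(1/\eta))$, such that the following holds. If $2^{w-1}\le|S|\le2^w$, then the set
$$S_1=\{x\in S:|S\cap(x+L)|\le2^d\}$$
satisfies $\mathbb E|S_1|\ge(\rho-2/w)|S|$.

*Proof.* **Construction.** Let $d_i=\lfloor w2^{-i}\rfloor$ and $t^*=\lfloor\frac14\log w\rfloor$. In stage $t=1,\dots,t^*$ we maintain a chain
$$0=L_0\subset L_1\subset\dots\subset L_t\subset U_t\subset\dots\subset U_1\subset U_0=E,$$
with $\dim L_i=w-d_i$ and $\dim U_i=w+d_i$.

To *refresh* a level $i<t$, take a new $L_i$ from the flag SPLIT$(L_{i-1},L_{i+1})$ and a new $U_i$ from SPLIT$(U_{i+1},U_{i-1})$. To refresh level $t$, take both $L_t$ and $U_t$ from SPLIT$(L_{t-1},U_{t-1})$.

Stage $t$ has five rounds. The first creates level $t$ by refreshing it. The other four refresh all odd, all even, all odd, and all even levels in $\{1,\dots,t\}$. Each round draws fresh random bits, which all its calls to SPLIT share. Output $L=L_{t^*}$ and $d=d_{t^*}$. The seed length is as claimed.

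**The potential.** Let $\mathcal K$ consist of all subspaces that occur for any seed, including those inside SPLIT. Then $\log|\mathcal K|\le\mathrm{polylog}\,w$. Fix a point $x$ that is not exceptional in Lemma 6, and let $g$ be its profile. This profile does not depend on the seed. Let $\tau'=\mathrm{polylog}\,w$ bound both $\tau+1$ and the additive terms in Lemma 7. In particular $|g(E)-w|\le\tau'$. Define
$$a_i=g(L_i),\qquad b_i=g(U_i)+\dim E/U_i-g(E),\qquad e_i=a_i+b_i.$$
By (P1), these sequences start at 0 and are nondecreasing in $i$. During stage $t$, put
$$\Phi=\sum_{i=1}^t4^{t-i}e_i,$$
with the convention $e_t=e_{t-1}$ before level $t$ is created.

**One round.** Condition on the past, and suppose $\Phi\le d_t/5$. Then every $e_i\le d_t/5$. We check that Lemma 7 applies to each call.

* For $L_i$ with $i<t$, we have $s=3d_{i+1}+O(1)$, $r=d_{i+1}+O(1)$ and $j=a_{i+1}-a_{i-1}\le d_{i+1}/5$. Part 1 applies.
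* For $U_i$ with $i<t$, we have the same $s$, with $s-r=d_{i+1}+O(1)$ and $s-j=b_{i+1}-b_{i-1}\le d_{i+1}/5$. Part 2 applies.
* For level $t$, we have $s=4d_t+O(1)$ and $j=d_{t-1}+b_{t-1}-a_{t-1}+g(E)-w$. Hence $|j-2d_t|\le d_t/5+O(\tau')$. Part 1 applies to $L_t$, where $r=3d_t+O(1)$. Part 2 applies to $U_t$, where $r=d_t+O(1)$.

So each refreshed level gets a new value $e_{i-1}+\xi_i$, where $\xi_i\ge0$ and
$$\mathbb E\xi_i\le\eta e_{i+1}+2\tau'\quad(i<t),\qquad\mathbb E\xi_t\le5\eta d_t+2\tau'.$$
Let $\Xi=\sum4^{t-i}\xi_i$, summed over the refreshed levels. Since $4^t\le w^{1/2}$ and $d_t=\Omega(w^{3/4})$,
$$\mathbb E\,\Xi\le4\eta\Phi+5\eta d_t+4^t\tau'\le6\eta d_t.$$
This uses only linearity of expectation, so sharing random bits is harmless. Call the round *good* if $\Xi\le d_t/1000$. By Markov's inequality, it is good with conditional probability at least $1-6000\eta$.

**One stage.** We claim that as long as all rounds are good, $\Phi\le d_t/5$ throughout stage $t$ and $\Phi\le d_t/100$ at its end.

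Passing from stage $t-1$ to stage $t$ multiplies $\Phi$ by at most 5. By induction, the stage starts with $\Phi\le5d_{t-1}/100\le0.101\,d_t$. A round increases $\Phi$ by at most $\Xi$, because $e_{i-1}\le e_i$. Thus $\Phi\le0.11\,d_t$ throughout the stage.

Consider an odd round followed by an even round. In terms of the values before both rounds, an odd level ends at $e_{i-1}+\xi_i$. An even level ends at
$$e_{i-2}+\xi_{i-1}+\xi_i\le e_{i-1}+\xi_{i-1}+\xi_i.$$
Consequently
$$\Phi_{\rm new}\le\tfrac14\Phi+\tfrac54\Xi_{\rm odd}+\Xi_{\rm even}\le\tfrac14\Phi+0.00225\,d_t.$$
Two applications take $0.11\,d_t$ below $0.01\,d_t$. This proves the claim.

All $5t^*\le2\log w$ rounds are therefore good with probability at least $\rho$. In that case $\log|S\cap(x+L)|\le d/100+\tau\le d$. Summing over the non-exceptional $x$ finishes the proof. ∎

## 6. Proof of Theorem 2

Lemma 8 leaves an error of order $w^{3/4}$ bits. We confine it to a quotient of dimension $O(w^{0.9})$ and recurse. On one side we use (T4). On the other we need the following lemma, which dualizes the use of designs in [Tre, TUZ].

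**Lemma 9.** Let $V$ be an $\mathbb F_2$-space of dimension at most $2w$. There is an explicit random subspace $K\subseteq V$, with $\dim K\le2w^{0.9}$ and seed length $O(\log w)$, with the following property. If $\nu$ has Shannon entropy at least $\dim V-\Delta$, then the expected statistical distance of $\nu\bmod K$ from uniform is $O(\sqrt{\Delta/w^{0.85}})$.

*Proof.* Let $m$ be a power of two in $[w^{0.85},2w^{0.85}]$. Take the list $(v_u)$ from (T5) and the first design in (T6). For a uniform string $y$ indexed by the design's universe, put $z_j=v_{y|I_j}$.

Choose $j\in[m]$ uniformly. Let $K$ be the span of all values taken by $z_1,\dots,z_{j-1}$ as $y|_{I_j}$ varies and the other bits stay fixed. Then $\dim K\le mw^{0.05}$, and $z_j$ is independent of $K$.

For a subspace $W$, let $\nu_W$ be $\nu$ averaged over the cosets of $W$. The quantity
$$\mathrm{JS}(W,v)=H(\nu_{W+\langle v\rangle})-H(\nu_W)$$
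is the Jensen–Shannon divergence between $\nu_W$ and its translate by $v$. By data processing, it does not increase when $W$ grows. Telescoping gives $\sum_j\mathrm{JS}(\langle z_1,\dots,z_{j-1}\rangle,z_j)\le\Delta$ for every $y$. Hence $\mathbb E\,\mathrm{JS}(K,z_j)\le\Delta/m$.

Put $\psi=\sqrt{\nu_K}$. Jensen–Shannon divergence dominates a constant times squared Hellinger distance, so $\mathrm{JS}(K,v)=\Omega(\|\psi-\psi(\cdot+v)\|_2^2)$. Let $\psi_0$ be the square root of the uniform distribution. Parseval's identity and (T5) give
$$\mathbb E_u\|\psi-\psi(\cdot+v_u)\|_2^2\ge1-\langle\psi,\psi_0\rangle^2.$$
By Cauchy–Schwarz, the right side is at least the squared statistical distance of $\nu_K$ from uniform. Average over $K$ and apply Jensen's inequality. ∎

Suppose $L\subseteq U$ and $\dim U/L=2u$. Say that a set *fits* $(L,U)$ if it has at most one point in each coset of $L$ and at most $2^u$ points in each coset of $U$.

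**Lemma 10.** Let $w'=\lceil3w^{0.9}\rceil$. There are explicit random subspaces $L'\subseteq U'\subseteq E$ of dimensions $w-w'$ and $w+w'$, with seed length $O(\log w\log(1/\eta))$, such that the following holds. If $|S|\le2^w$, the largest subset of $S$ that fits $(L',U')$ has expected size at least $(\rho-O(w^{-0.05}))|S|$.

*Proof.* First suppose $|S|\ge2^{w-1}$. Take $L$, $d$ and $S_1$ from Lemma 8.

Apply (T4) on the space $L$, with $\kappa=d$ and $\delta=1/w$. Its kernel has dimension at least $w-3d\ge w-w'$, so we can choose $L'$ inside it. Each coset of $L$ holds at most $2^d$ points of $S_1$. So keeping one point of $S_1$ per coset of $L'$ loses at most $|S|/w$ points in expectation.

Give each coset of $L$ a mass equal to $2^{-w}$ times its number of points of $S_1$. Add a constant to obtain a probability distribution $\nu$ on $E/L$. Its atoms are at most $2^{d+1-w}$, and $\dim E/L=w+d$. So Lemma 9 applies with $\Delta=2d+1$. Choose $U'$ to contain the preimage of the resulting subspace $K$. Then $\nu\bmod U'$ has expected distance $O(w^{-0.05})$ from uniform.

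The uniform mass of a coset of $U'$ is $2^{w'-w}$. Trimming every such coset to $2^{w'}$ points therefore loses $O(w^{-0.05})2^w=O(w^{-0.05})|S|$ points in expectation. This proves the lemma for large $S$.

If $0<|S|<2^{w-1}$, greedily take disjoint translates of $S$ until their union has size in $[2^{w-1},2^w]$. This is possible because fewer than $2^{2w}$ translates meet the union at each step. Fitting is invariant under translation and passes to subsets. So the fitting fraction of $S$ is at least that of the union. ∎

*Proof of Theorem 2.* Let $w_*$ be a large constant depending on $\varepsilon$. We may assume $\kappa\ge w_*$. Otherwise (b) is trivial, and for (a) and (c) we raise $\kappa$ to $w_*$, padding the input if needed. We may also assume $\varepsilon\le1$.

First map $\mathbb F_2^n$ linearly to $\mathbb F_2^{2\kappa}$, as follows. Apply (T4) with $\delta=\varepsilon/4$. If its output has at most $2\kappa$ bits, pad with zeros. Otherwise its length is $n_1=O(\log n)$. In that case multiply by a uniform element of $\mathbb F_{2^{n_1}}$ and keep $2\kappa$ bits, so that distinct points collide with probability $2^{-2\kappa}$. In both cases the seed length is $O(\log n)$, and a set $S$ of size at most $2^\kappa$ has expected image size at least $(1-\varepsilon/2)|S|$.

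The image fits $(0,\mathbb F_2^{2\kappa})$. In general, suppose the current set fits $(L,U)$ with $\dim U/L=2w$. Modulo $L$, each coset of $U$ is a translate of $U/L\cong\mathbb F_2^{2w}$ that holds at most $2^w$ points. Apply Lemma 10 to $U/L$ with fresh bits, using the same $(L',U')$ for all cosets. The expected retained fraction is at least $\rho-O(w^{-0.05})$.

Repeat until $w<w_*$. Since $w'\le w^{0.95}$, the values of $\log w$ decrease geometrically. The final subspaces have dimensions $\kappa-w$ and $\kappa+w$.

For (a) and (b), use $\eta=(\log w)^{-2}$ at each level. The seed lengths sum to $O(\log\kappa\log\log\kappa)$. The losses sum to $\sum O(1/\log w)=O(1/\log w_*)\le\varepsilon/2$. The quotient by the final $L$ is injective on the retained set, which proves (a).

For (b), take the quotient by the final $U$. By convexity, we may assume $X$ is uniform on a set of size $2^\kappa$. The retained points contribute probability at most $2^{w-\kappa}$ to each of the $2^{\kappa-w}$ outputs. So the distance from uniform is at most the lost fraction.

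For (c), use $\eta=10^{-7}$ and the quotient by the final $L$. The seed lengths sum to $O(\log\kappa)$. Each level retains an expected fraction at least $w^{-0.002}-O(w^{-0.05})\ge w^{-0.01}$. Since $\sum\log w\le20\log\kappa$, the product of these fractions is at least $\kappa^{-1/5}$. ∎

## 7. The decoder

The decoder of [CI] needs a hash function that isolates almost all large coordinates. Ours needs only one with a fairly large image. It combines hashing with a second, noise-reducing stage at each scale, an idea from [GSTV].

Let $G$ be an index set with $|G|\le2^n$. The *table* of $z\in\mathbb C^G$ under a map on $G$ lists the sums of $z$ over the fibres of that map. Suppose we have the following efficiently computable maps.

* **(H1)** For each power of two $K$ in use, a family $\mathcal H_K$ of at most $\Lambda$ maps, each with range of size at most $\Lambda K$. Every set of at least $K/2$ points has an image of size at least $K/\Lambda$ under some member.
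* **(H2)** For each power of two $q$, maps $\phi_1,\dots,\phi_q$ with ranges of size $O(q\log 2q)$. Two distinct points agree under at most $n$ of them.
* **(H3)** Maps $\chi_1,\dots,\chi_n$ with ranges of size $\mathrm{poly}(n)$, from whose values a point can be efficiently recovered.

**An update.** Fix $h\in\mathcal H_K$ and $q$, and put $\mu=n/q$. A *bucket* is a fibre of $h$, and a *cell* is a fibre of some $(h,\phi_u)$. Using the tables of the current residual $z$ under the maps $(h,\phi_u)$ and $(h,\phi_u,\chi_a)$, do the following.

1. In each cell guess a point. For each $a$, its $\chi_a$-value is the one whose part of the cell has the largest absolute sum.
2. Call $i$ a *candidate* if it is guessed in its own cell for more than $q/2$ values of $u$. Let $\tilde z_i$ be the average over $u$ of the sum of its cell.
3. In each bucket that has candidates, choose one with largest $|\tilde z_i|$ and subtract $\tilde z_i$ from $z_i$. We say that $i$ is *touched*.

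Define the *noise* of a bucket $B$ as $\zeta_B=\mu\|z_B\|_1$, measured before the update. The update has two properties.

* **(U1)** The touched coordinate in $B$ ends with magnitude at most $\zeta_B$.
* **(U2)** If $\max_B|z|>2\zeta_B$, some coordinate in $B$ is touched, and its previous magnitude was at least $\max_B|z|-2\zeta_B$.

To see this, fix $i\in B$. By (H2), the $\ell_1$ mass of the other points in its cell is at most $\zeta_B$ on average over $u$. So $|\tilde z_i-z_i|\le\zeta_B$, which is (U1). If $|z_i|>2\zeta_B$, Markov's inequality shows that this mass is less than $|z_i|$ for more than half of the $u$. For those $u$, step 1 guesses $i$. Thus the maximizer in (U2) is a candidate, and (U2) follows from the estimation bound.

**Lemma 11.** Let $k\le 2^n$ be a power of two, let $0<\delta\le1$, and let $p\in\{1,2\}$. A fixed sequence of updates turns any $z$ with $\|z\|_1\le R$ into a residual $z'$ with
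$$\|z'_T\|_p\le(n+1)\,\delta\,k^{1/p-1}R\qquad\text{for all }|T|\le k.$$
The tables have total size $k\,\mathrm{poly}(\Lambda n/\delta)$. Given the initial tables, the updates take $k^{2-1/p}\mathrm{poly}(\Lambda n/\delta)$ operations.

*Proof.* Put $\gamma_K=\delta(K/k)^{1-1/p}$, $\theta_K=\gamma_KR/K$ and $I=\lceil7\Lambda/\delta\rceil$. Run phases $K=k,k/2,\dots,1$. Phase $K$ makes $I$ passes through $\mathcal H_K$, with one update per map. It uses the least power of two $q$ such that
$$\mu=\frac nq\le\frac{\gamma_K}{100(n+1)\Lambda I}.$$
This schedule does not depend on $R$.

By (U1), an update multiplies $\|z\|_1$ by at most $1+\mu$. The values of $\mu$ sum to at most $1/100$, so $\|z\|_1\le2R$ always. Thus one update in phase $K$ has total noise at most $K\theta_K/(50(n+1)\Lambda I)$. Since $\gamma_K$ does not increase from one phase to the next, all updates from the start of phase $K$ onward have total noise at most $K\theta_K/50$.

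*Claim: from the end of phase $K$ onward, fewer than $K$ coordinates exceed $\theta_K$ in magnitude.*

Call a coordinate *big* if its magnitude exceeds $\frac34\theta_K$. At most $2K/\delta$ coordinates are big when the phase starts. For $K=k$ this follows from $\|z\|_1\le R$. For smaller $K$ it follows by induction, since $\theta_{2K}=2^{-1/p}\theta_K\le\frac34\theta_K$.

By (U1) and the noise bound, at most $K/30$ touches from now on leave a big value behind. So the phase contains at most $3K/\delta$ touches of big coordinates.

Suppose a pass starts with at least $K/2$ coordinates above $\theta_K$. By (H1), some $h\in\mathcal H_K$ spreads them over at least $K/\Lambda$ buckets. Choose one such coordinate in each of these buckets. When $h$ is processed, at most $K/(2\Lambda)$ buckets have noise above $\theta_K/8$. In each remaining bucket, either the chosen coordinate was already touched in this pass while big, or it is unchanged and (U2) forces a touch of a big coordinate now. So the pass touches at least $K/(2\Lambda)$ big coordinates.

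This can happen in at most $6\Lambda/\delta<I$ passes. Hence at some moment fewer than $K/2$ coordinates exceed $\theta_K$. Later touches create at most $K/30$ more. The claim follows.

The $K$-th largest magnitude in $z'$ is therefore at most $\theta_K$. Summing over dyadic ranges gives
$$\|z'_T\|_p^p\le\sum_KK\theta_K^p\le(n+1)\big(\delta k^{1/p-1}R\big)^p.$$

For the cost, we suppress factors $\mathrm{poly}(\Lambda n/\delta)$. Phase $K$ has $q\approx(k/K)^{1-1/p}$, so its tables have total size $Kq^2\le k$. A bucket has $O(q\log 2q)$ candidates, each estimated with $q$ lookups. So finding the touches also costs $Kq^2$. There are about $k$ touches in all, and each must be entered in about $k^{1-1/p}$ tables. ∎

*Proof of Theorem 1.* Let $G=\mathbb F_2^n$. Theorem 2(c) gives (H1) with $\Lambda=n^{O(1)}$. For (H2), use $\phi_u(i)=\sum_ai_au^{a-1}$ for $u\in\mathbb F_q$. For (H3), use the coordinates.

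All these maps, and all tuples of them, are $\mathbb F_2$-linear. For a linear map $h$ into $\mathbb F_2^r$, the Walsh–Hadamard transform of the table of $x$ is $t\mapsto\hat x(h^\top t)$. So the table is obtained from $2^r$ fixed queries and one fast transform, as in [CI]. The tables of a known sparse vector are computed directly.

Start with $y=0$ and repeat the following step. Apply Lemma 11 to $x-y$, with $\delta=\varepsilon/(12(n+1))$ and with $k$ rounded up to a power of two inside the lemma. Add everything that was subtracted to $y$, obtaining a vector $v$. Let $y_{\rm new}$ keep the $k$ largest entries of $v$.

Put $e=x-v$. Let $T$ and $T'$ index the $k$ largest entries of $x$ and of $v$. Pair each $i\in T\setminus T'$ with a distinct $i'\in T'\setminus T$. Then $|x_i|\le|x_{i'}|+|e_i|+|e_{i'}|$. So for $r\in\{1,p\}$,
$$\|x-y_{\rm new}\|_r\le\sigma_k(x)_r+\|e_T\|_r+2\|e_{T'}\|_r\le\sigma_k(x)_r+\tfrac\varepsilon4k^{1/r-1}\|x-y\|_1.\tag{4}$$
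The last step uses Lemma 11, together with Hölder's inequality when $r<p$. Iterate (4) with $r=1$, and use $r=p$ for the last step. After $t$ steps,
$$\|x-y\|_p\le\sigma_k(x)_p+k^{1/p-1}\big(\tfrac\varepsilon3\sigma_k(x)_1+4^{-t}\|x\|_1\big).$$

The vector $Nx$ is integral, and $\|x\|_1\le N2^b$. So $t=O(n+b+\log(1/\varepsilon))$ steps make $4^{-t}\|x\|_1\le\nu:=\varepsilon/(3N^2)$. Finally, move each entry of $y$ that is within $\nu$ of a multiple of $1/N$ to that multiple.

If $\sigma_k(x)_1=0$, this recovers $x$ exactly. Otherwise $\sigma_k(x)_1\ge1/N$, the change in $\ell_p$ norm is at most $k^{1/p}\nu$, and (1) follows. All numbers used in the updates are dyadic rationals of length $\mathrm{poly}(n,b,1/\varepsilon)$. ∎

*Proof of Corollary 3.* Let $\Omega$ be the query set for Lemma 11 with $p=2$ and $\delta=1/(n+1)$, so that $|\Omega|\le kn^{O(1)}$. If $\hat z|_\Omega=0$, all tables vanish and $z'=z$. Hence the $k$ largest entries of $z$ have $\ell_2$ norm at most $\|z\|_1/\sqrt k$. The other entries are each at most $\|z\|_1/k$ in magnitude, so they obey the same bound. Take $k=m/n^{O(1)}$. If this is less than 1, the statement is trivial. ∎

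## 8. Cyclic groups

We apply the decoder to an interval of integers, with reductions modulo integers as the maps. We may assume $N$ is large. In this section, put $n=3\lceil\log N\rceil$ and $G=\mathbb Z\cap[-nN,nN]$, so that $|G|\le2^n$.

Two distinct points of $G$ agree modulo at most $n$ primes. So the first $q$ primes give (H2). The first $n$ primes give (H3) by Chinese remaindering. For (H1) we use the reconstruction argument of [Tre, RRV] with the Chinese remainder code.

**Lemma 12.** For $K=O(nk)$, there are explicit families of moduli that satisfy (H1) on $G$ with $\Lambda=n^{O((\log2k)^{2/3})}$.

*Proof.* Let $a=\lceil(\log2k)^{1/3}\rceil$. Index the first $2^a$ primes as $p_u$, $u\in\{0,1\}^a$. Let $P=O(a2^a)$ be the largest, and put $\beta=2^a/(2n)$. Fix $d=O(a^2\log n)$ large enough for the second design in (T6) with any $m\le n$.

Let $m$ be maximal with $n2^{d+a}P^m<K/2$. If no $m\ge1$ qualifies, the modulus 1 suffices. Otherwise $m\le n$ and $P^m=O(k)$, so $m=O(a^2)$. For $y\in\{0,1\}^d$, let $Q_y$ be the least common multiple of $p_{y|I_1},\dots,p_{y|I_m}$. There are $2^d=n^{O(a^2)}$ such moduli, each at most $K$. By maximality of $m$,
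$$K/\beta^m\le2n2^{d+a}P\,(P/\beta)^m=n^{O(a^2)}.$$
So it suffices to show that $|S\bmod Q_y|\le\beta^m$ for all $y$ implies $|S|<K/2$.

View $S\bmod Q_y$ as a set of sequences of $m$ residues, and give it the uniform distribution. For $i\in S$, let $\pi_{y,j}(i)$ be the conditional probability that the $j$-th residue agrees with that of $i$, given that the earlier ones do. Then $\prod_j\pi_{y,j}(i)\ge\beta^{-m}$. By averaging, each $i$ has an index $j$ and a setting of $y$ outside $I_j$ such that
$$\mathbb E_u\log\big(1/\pi_{y,j}(i)\big)\le\log\beta,\qquad\text{where }u=y|_{I_j}.$$
Label $i$ by $j$, by this setting, and by its residues modulo the at most $m$ primes that occur before position $j$ as $u$ varies. There are at most $n2^dP^m$ labels.

Let $X$ be uniform on the $s$ points with a given label. For each $u$, the label determines the conditional distribution that defines $\pi_{y,j}$. So Gibbs' inequality gives $\mathbb E_uH(X\bmod p_u)\le\log\beta$.

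On the other hand, the collision probability of $X\bmod p_u$ is at most $1/s+n2^{-a}$ on average over $u$. Hence $\mathbb E_uH(X\bmod p_u)\ge-\log(1/s+n2^{-a})$. Together these bounds force $s\le2^a$. Therefore $|S|\le n2^{d+a}P^m<K/2$. ∎

*Proof of Theorem 4.* We pass from $\mathbb Z_N$ to $G$ with a Gaussian window, in the spirit of [MZIC]. Write $e(u)=\exp(2\pi\mathrm iu)$ and $\hat x(t)=\sum_jx_je(jt/N)$. Let $\omega$ be the convolution of $1_{[0,1]}$ with $\exp(-\pi u^2)$. Then $\omega\ge0$ and $\sum_{a\in\mathbb Z}\omega(u+a)=1$. Both $\omega$ and $\hat\omega(\xi)=\int\omega(u)e(-u\xi)\,du$ have Gaussian decay. Poisson summation gives
$$\sum_{j\in\mathbb Z}\omega(j/N)\,x_{j\bmod N}\,e(j\theta)=\sum_{t\in\mathbb Z}\hat\omega(t-N\theta)\,\hat x(t).\tag{5}$$

Define the lift $x^\uparrow\in\mathbb C^G$ by $x^\uparrow_j=\omega_jx_{j\bmod N}$, where $\omega_j\ge0$ approximates $\omega(j/N)$ from below to within $2^{-n^2}$. The lift is linear and does not increase the $\ell_1$ norm. Summing it over residue classes modulo $N$ returns $x$ up to $\ell_1$ error $2^{-\Omega(n^2)}\|x\|_1$.

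Truncate the right side of (5) to $|t-N\theta|\le n$, evaluate it at $\theta=0,1/Q,\dots,(Q-1)/Q$, and apply an FFT of length $Q$. This gives the table of $x^\uparrow$ modulo $Q$ from $O(nQ)$ fixed samples, with error $\nu=2^{-\Omega(n^2)}\|x\|_1$ per entry. A tuple of moduli is handled by its least common multiple. Lifts of known sparse vectors are subtracted directly.

Lemma 11 tolerates these errors. The proofs of (U1) and (U2) hold with $\zeta_B=\mu\|z_B\|_1+\nu$. Choose $R_0=N^{O(1)}\nu$ so that $\Lambda K\nu\le\mu R_0$ in every phase. Then an update has total noise at most $\mu(\|z\|_1+R_0)$, and it multiplies $\|z\|_1+R_0$ by at most $1+\mu$. So the proof of the lemma goes through with $R=\|z\|_1+R_0$.

Run the outer loop of Theorem 1. In each step, apply Lemma 11 to $(x-y)^\uparrow$ with sparsity $k'\ge(2n+1)k$, and sum the subtracted vector over residue classes modulo $N$. Each class has at most $2n+1$ points in $G$. So any $k$ classes have at most $k'$ points, and summation increases the $\ell_p$ norm by a factor of at most $(2n+1)^{1-1/p}$. That factor is cancelled by the change from $k^{1/p-1}$ to $k'^{\,1/p-1}$.

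Thus (4) holds with an additional error $2^{-\Omega(n^2)}(\|x\|_1+\|x-y\|_1)$. After $O(\log N)$ steps we have the stated guarantee. Lemmas 11 and 12 give the stated costs. ∎

## References

* [AKS] M. Ajtai, J. Komlós, E. Szemerédi. Sorting in $c\log n$ parallel steps. *Combinatorica*, 1983.
* [BGIKS] R. Berinde, A. Gilbert, P. Indyk, H. Karloff, M. Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. Allerton 2008.
* [BY] J. Bourgain, A. Yehudayoff. Expansion in $SL_2(\mathbb R)$ and monotone expanders. *GAFA*, 2013.
* [CI] M. Cheraghchi, P. Indyk. Nearly optimal deterministic algorithm for sparse Walsh–Hadamard transform. arXiv, 2015.
* [CL] M. Cheraghchi, J. Lyu. A nonadaptive sparse Fourier transform in every dimension. arXiv:2611.25334.
* [CRVW] M. Capalbo, O. Reingold, S. Vadhan, A. Wigderson. Randomness conductors and constant-degree lossless expanders. STOC 2002.
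* [DKSS] Z. Dvir, S. Kopparty, S. Saraf, M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. *SICOMP*, 2013.
* [DS] Z. Dvir, A. Shpilka. Towards dimension expanders over finite fields. *Combinatorica*, 2011.
* [GGMT] W. T. Gowers, B. Green, F. Manners, T. Tao. On a conjecture of Marton. arXiv:2311.05762.
* [GLR] V. Guruswami, J. Lee, A. Razborov. Almost Euclidean subspaces of $\ell_1^N$ via expander codes. *Combinatorica*, 2010.
* [GSTV] A. Gilbert, M. Strauss, J. Tropp, R. Vershynin. One sketch for all: fast algorithms for compressed sensing. STOC 2007.
* [GUV] V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *JACM*, 2009.
* [Ind] P. Indyk. Explicit constructions for compressed sensing of sparse signals. SODA 2008.
* [Iw] M. Iwen. Improved approximation guarantees for sublinear-time Fourier algorithms. *ACHA*, 2013.
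* [KM] C. Kümmerle, D. Mixon. Explicit restricted isometries with $k=m^{2/3-o(1)}$. arXiv:2611.14475.
* [LN] Y. Li, V. Nakos. Deterministic sparse Fourier transform with an $\ell_\infty$ guarantee. arXiv:1903.00995.
* [LZ] X. Li, Y. Zhong. Explicit directional affine extractors and improved hardness for linear branching programs. arXiv:2304.11495.
* [MZIC] S. Merhi, R. Zhang, M. Iwen, A. Christlieb. A new class of fully discrete sparse Fourier transforms. arXiv:1706.02740.
* [NN] J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. *SICOMP*, 1993.
* [NW] N. Nisan, A. Wigderson. Hardness vs. randomness. *JCSS*, 1994.
* [RRV] R. Raz, O. Reingold, S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. *JCSS*, 2002.
* [Tre] L. Trevisan. Extractors and pseudorandom generators. *JACM*, 2001.
* [TU] A. Ta-Shma, C. Umans. Better condensers and new extractors from Parvaresh–Vardy codes. CCC 2012.
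* [TUZ] A. Ta-Shma, C. Umans, D. Zuckerman. Lossless condensers, unbalanced expanders, and extractors. *Combinatorica*, 2007.
* [TV] T. Tao, V. Vu. *Additive Combinatorics*. Cambridge University Press, 2006.
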